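\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Sel}{\operatorname{Sel}}

\begin{document}

\title{The section conjecture for modular curves of large prime level over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
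Let $K$ be a number field of degree $d$ and let $N$ be a prime that is large in terms of $d$. We prove that every locally geometric Galois section of $X_1(N)$ over $K$ comes from a $K$-rational point. The same holds for $X_0(N)$ if no subfield of $K$ has an automorphism of order two. Together with the recently announced $p$-adic section conjecture, this gives Grothendieck's section conjecture for these curves. Nothing is assumed about Mordell--Weil or Tate--Shafarevich groups over $K$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, $K$ is a number field of degree $d$ and $N$ is a prime. Let $Y$ be a curve of genus at least two over $K$. Grothendieck's section conjecture predicts that every section of $\pi_1(Y)\to G_K$ comes from a point of $Y(K)$. According to the recent preprint \cite{OpenAI}, a section comes from a point over each non-archimedean completion of $K$. What remains is to show that these local points are one global point. By work of Stoll \cite{Stoll}, this is so for $X_0(N)$ and $X_1(N)$ when $K=\QQ$. Our purpose is to treat number fields of arbitrary degree, for all $N$ beyond a bound that depends only on $d$ (Theorem~\ref{thm_main_intro}).

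Stoll's argument needs a non-zero quotient of the Jacobian whose Selmer groups \emph{over $K$} are finite. Over $\QQ$ the winding quotient $J_e$ of $J_0(N)$ has this property, but the theorems that prove it do not apply over a general number field. We shall use the arithmetic of $J_e$ over $\QQ$ only. As in the work of Kamienny \cite{Kamienny} and Merel \cite{Merel} on torsion points, we add up the $d$ conjugates of a point and project the sum to $J_e$. The proof has three parts.
\begin{itemize}
\item In Section~\ref{sec_selmer} we show that if a Selmer class satisfies one of finitely many linear relations at each place, then it satisfies one of them globally.
\item In Section~\ref{sec_corr} we average the eigenvalues of an arbitrary algebraic correspondence on $X_0(N)$ against the central values $L(f,1)$. The average is small unless the correspondence is modular.
\item In Section~\ref{sec_global} we deduce a description of the positive-dimensional fibres of the sum map $X_0(N)^d\to J_e$. The local points of a section all lie in one fibre, and the first step then shows that they are global.
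\end{itemize}

\subsection{Set up}
A curve over a field is smooth, projective and geometrically connected. We write $G_M$ for the absolute Galois group of a field $M$.

\subsubsection{Sections}
A \emph{section} of a curve $Y/K$ is a continuous splitting $s$ of $\pi_1(Y)\to G_K$, taken up to conjugation by the geometric fundamental group. A point $a\in Y(K)$ defines a section $s_a$. We call $s$ a \emph{Selmer section} if, for every finite place $v$ of $K$, its restriction to $G_{K_v}$ is the section of a point $y_v\in Y(K_v)$.

\subsubsection{Selmer families}
Let $A$ be an abelian variety over a number field $M$ and put $\widehat TA=\prod_\ell T_\ell A$. For a finite place $u$ of $M$, the Kummer map embeds $A(M_u)$ in $H^1(M_u,\widehat TA)$. We set
\[
\Sel(M,A)=\{\eta\in H^1(M,\widehat TA):\ \eta_u\in A(M_u)\text{ for every finite place }u\}.
\]
This group contains $A(M)$. It is functorial in $A$ and compatible with restriction and corestriction.

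\begin{defn}\label{defn_family}
Let $Y/K$ be a curve of positive genus. A family of points $y_v\in Y(K_v)$, indexed by the finite places of $K$, is a \emph{Selmer family} if there are a finite extension $M/K$, a point $o\in Y(M)$ and a class $\xi\in\Sel(M,\Jac Y)$ such that $\xi_u=[y_v-o]$ whenever $u\mid v$. The family is \emph{global} if there is $a\in Y(K)$ with $y_v=a$ for all $v$.
\end{defn}

In this definition we may enlarge $M$ and change $o$ freely. A $K$-morphism between curves of positive genus takes Selmer families to Selmer families.

\subsubsection{Modular curves}\label{subsubsec_modular}
Put $X=X_0(N)$. Let $g$ be its genus, $J$ its Jacobian and $w$ the Fricke involution. We always take $N$ large enough that $g\ge2$, and embed $X$ in $J$ by $\iota(x)=[x-\infty]$. The curve $X_1(N)/\QQ$ is the one that classifies elliptic curves with a point of order $N$.

The set $\cB$ of normalized newforms of weight two on $\Gamma_0(N)$ is an orthogonal basis of $S=H^0(X_\CC,\Omega^1)$. Let $S_e$ be the span of those $f\in\cB$ with $L(f,1)\ne0$. By the functional equation, $w$ acts on $S_e$ as $-1$. The winding quotient $\pi:J\to J_e$ is the quotient over $\QQ$, with connected kernel, whose invariant differentials pull back to $S_e$. By the theorem of Kolyvagin--Logachev \cite{KL}, both $J_e(\QQ)$ and the Tate--Shafarevich group of $J_e/\QQ$ are finite. The cohomology of $G_\RR$ is killed by $2$, so this implies that
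\begin{equation}\label{eq_KL}
\Sel(\QQ,J_e)\ \text{ is killed by a positive integer.}
\end{equation}

For $X_0(N)$, but not for $X_1(N)$, we need a hypothesis on $K$.
\begin{itemize}
\item[\textbf{(Inv)}] No subfield of $K$ has an automorphism of order two.
\end{itemize}
It holds whenever $d$ is odd. It also holds if $d\ge3$ and $K$ has no subfields other than $\QQ$ and $K$.

\subsection{Results}
\begin{theorem}\label{thm_main_intro}
There is an absolute constant $c>1$ with the following property. Let $K$ be a number field of degree $d$, let $N\ge c^d$ be a prime, and let $Y$ be a curve over $K$. Suppose that one of the following holds.
\begin{itemize}
\item[i)] There is a non-constant $K$-morphism $Y\to X_1(N)$.
\item[ii)] There is a non-constant $K$-morphism $Y\to X_0(N)$, and $K$ satisfies \textup{\textbf{(Inv)}}.
\end{itemize}
Then every Selmer family on $Y$ is global, and every Selmer section of $Y$ comes from a point of $Y(K)$.
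\end{theorem}

We prove this in \S\ref{subsec_proof}. It applies to $X_1(N')$, and under \textbf{(Inv)} to $X_0(N')$, for every level $N'$ with a prime factor $N\ge c^d$.

\begin{corollary}\label{cor_intro}
Let $N\ge c^d$ be prime. Let $Y=X_1(N)_K$, or let $Y=X_0(N)_K$ and assume \textup{\textbf{(Inv)}}.
\begin{itemize}
\item[i)] The map $a\mapsto s_a$ is a bijection from $Y(K)$ to the set of sections of $Y$.
\item[ii)] If an adelic point of $Y$ is orthogonal to $\operatorname{Br}(Y)$, then its components at the finite places are all equal to one point of $Y(K)$.
\end{itemize}
\end{corollary}

Part (i) is the only statement in this article that depends on the preprint \cite{OpenAI}. The main new ingredient is the following geometric theorem, proved in \S\ref{subsec_fibres}.

\begin{theorem}\label{thm_indep_intro}
Let $N\ge c^d$ be prime, let $C$ be a complex curve, and let $\varphi_1,\dots,\varphi_r:C\to X_\CC$ be non-constant morphisms, where $r\le d$. Suppose that $\varphi_j\ne\varphi_i$ and $\varphi_j\ne w\varphi_i$ whenever $i\ne j$. Then the maps
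\[
\varphi_i^*:S_e\longrightarrow H^0(C,\Omega^1)\qquad(1\le i\le r)
\]
are linearly independent over $\RR$.
\end{theorem}

There is no condition on the genus of $C$ or on the degrees of the $\varphi_i$.

\begin{remark}
These results do not settle the section conjecture for all modular curves over all number fields. Levels whose prime factors are all smaller than $c^d$ are not covered. Nor is $X_0(N)$ when \textbf{(Inv)} fails, for instance over quadratic fields. The reason is that the curve $\{(x,wx)\}$ is contracted by the sum map $X^2\to J_e$. We also note that the proof does not determine the set $X_0(N)(K)$.
\end{remark}

\subsection{Related prior work}
Stoll \cite{Stoll} proved that finite abelian descent cuts out the rational points of a curve which maps non-trivially to an abelian variety with finite Mordell--Weil and Tate--Shafarevich groups over the ground field. He applied this to modular curves over $\QQ$. Harari and Stix \cite{HarariStix} related descent to sections, and the resulting case of the section conjecture, for $X_0(N)$ and $X_1(N)$ over $\QQ$, is recorded in \cite{OpenAI}. Section~\ref{sec_selmer} adapts Stoll's arguments, which build on those of Serre, and Tamagawa's method of neighbourhoods \cite{Tamagawa}. Other approaches to Selmer sections use $p$-adic period maps \cite{BettsStix} or the Chabauty--Kim method \cite{BKL}.

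The formal immersion criterion of \cite{Kamienny, Merel} describes the sum map near a cuspidal point. Theorem~\ref{thm_indep_intro} controls it everywhere, which we need because the local points of a section are not known to be near the cusps at most places. VanderKam \cite{VanderKam} used averages of central values to prove that Hecke operators act independently on the winding quotient, and we extend that idea to arbitrary correspondences. The first moment that we need goes back to Duke \cite{Duke}. The principle that a correspondence commuting with a Hecke correspondence preserves the hyperbolic measure, and is therefore modular, is due to Clozel and Ullmo \cite{ClozelUllmo}.

\section{Selmer classes and their localizations}\label{sec_selmer}

\subsection{Simultaneous non-vanishing}
\begin{lemma}\label{lemma_cheb}
Let $A$ be an abelian variety over a number field $M$ and let $\eta_1,\dots,\eta_k\in\Sel(M,A)$. Suppose that at every finite place of $M$, at least one $\eta_i$ has trivial localization. Then $\eta_i=0$ for some $i$.
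\end{lemma}

\begin{proof}
Assume that all $\eta_i$ are non-zero. We look for a place at which none of them vanishes. The torsion subgroup of $H^1(M,T_\ell A)$ is $A(M)[\ell^\infty]$. Hence a class whose $\ell$-components are all torsion lies in $A(M)_{\rm tors}$. If it is non-zero, it is non-zero at every place, and we may discard it. For each remaining $i$, choose a prime $\ell_i$ such that the $\ell_i$-component of $\eta_i$ has infinite order, and a continuous cocycle $z_i$ representing this component. Let $m$ be the product of the primes $\ell_i$, and put
\[
M_\infty=M(A[m^\infty]),\qquad G=\Gal(M_\infty/M).
\]

We claim that $H^1(G,V_\ell A)=0$ for $\ell\mid m$. By a theorem of Bogomolov \cite{Bogomolov}, some $\gamma\in G$ acts on $T_\ell A$ as a scalar of infinite order. After replacing $\gamma$ by a power, we may assume that it acts trivially on $A[m]$. For each prime $\ell'\mid m$, its image in $\operatorname{GL}(T_{\ell'}A)$ then lies in a pro-$\ell'$ group. So the pro-$\ell$ part of $\gamma$ acts on $T_\ell A$ as a scalar $\lambda\neq1$, and trivially on $T_{\ell'}A$ for $\ell'\ne\ell$. It is therefore central in $G$. Hence $\lambda-1$ kills $H^1(G,V_\ell A)$, which proves the claim.

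By inflation-restriction, $z_i$ restricts to a non-zero homomorphism $G_{M_\infty}\to T_{\ell_i}A$. Its kernel is a closed subgroup of infinite index, and so has Haar measure zero. Thus there is $\sigma\in G_{M_\infty}$ with $z_i(\sigma)\ne0$ for all $i$. Choose $n$ such that $z_i(\sigma)\notin\ell_i^nT_{\ell_i}A$ for all $i$.

The action on $A[m^n]$ and the cocycles $z_i \bmod \ell_i^n$ factor through a finite Galois extension $M'/M$. By the Chebotarev density theorem, some finite place of $M'$ has decomposition group generated by the image of $\sigma$. This group acts trivially on $A[\ell_i^n]$, and $z_i\bmod\ell_i^n$ restricts to a non-zero homomorphism on it. Hence no $\eta_i$ vanishes at the place of $M$ below.
\end{proof}

Taking $k=1$, we see that a Selmer class is determined by its localizations.

\begin{corollary}\label{cor_finite}
Let $Y/K$ be a curve of positive genus and let $F\subset Y$ be a finite closed subscheme. A Selmer family $(y_v)$ with $y_v\in F(K_v)$ for all $v$ is global.
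\end{corollary}

\begin{proof}
Take $M$, $o$ and $\xi$ as in Definition~\ref{defn_family}, with $M/K$ Galois and all geometric points of $F$ defined over $M$. Lemma~\ref{lemma_cheb} applies to the classes $\xi-[a-o]$ for $a\in F(M)$, and gives $\xi=[a-o]$ for one such $a$. Then $a=y_v$ in $Y(M_u)$ whenever $u\mid v$. So $a$ is fixed by every decomposition group in $\Gal(M/K)$, and therefore $a\in Y(K)$.
\end{proof}

\subsection{From families to sections}
\begin{proposition}\label{prop_sections}
Let $s$ be a Selmer section of a curve $Y/K$ of genus at least two, with local points $(y_v)$.
\begin{itemize}
\item[i)] The family $(y_v)$ is a Selmer family.
\item[ii)] If $a\in Y(K)$ and $y_v=a$ for all $v$, then $s=s_a$.
\end{itemize}
\end{proposition}

\begin{proof}
i) Choose $M/K$ finite and $o\in Y(M)$. The abelianization of the geometric fundamental group is $\widehat T\Jac Y$, so the difference of $s|_{G_M}$ and $s_o$ defines a class in $H^1(M,\widehat T\Jac Y)$. For the section of a point $y$, this construction gives the Kummer class of $[y-o]$ (see \cite{Stix}). Hence the class has the required localizations.

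ii) Let $U\subset\pi_1(Y)$ be an open subgroup containing $s(G_K)$. It defines a finite \'etale cover $Y_U\to Y$ which is geometrically connected over $K$, and $s$ is a section of $Y_U$. For each $v$, the group $s(G_{K_v})$ is the decomposition group of a point above $y_v$ on the universal cover of $Y_{K_v}$. The image of that point on $Y_U$ is $K_v$-rational. So $s$ is a Selmer section of $Y_U$ whose local points lie in the fibre above $a$. By (i) and Corollary~\ref{cor_finite}, this fibre has a $K$-point.

Consequently, the set of points $\tilde a$ above $a$ on the universal cover of $Y$ whose decomposition group lies in $U$ is non-empty. These sets are closed in a profinite set and form a filtered family as $U$ varies, so they have a common point $\tilde a$. Its decomposition group lies in $\bigcap U=s(G_K)$. Both groups map isomorphically onto $G_K$, so they are equal. This means that $s=s_a$.
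\end{proof}

\section{Correspondences on $X_0(N)$ and central $L$-values}\label{sec_corr}
In this section we work over $\CC$.

\subsection{Eigenvalues of a correspondence}
\begin{defn}
A \emph{correspondence} is an integral closed one-dimensional subscheme $\Gamma\subset X\times X$ which dominates both factors. Let $p_1,p_2:\widetilde\Gamma\to X$ be the projections from its normalization. The pair $(a,b)=(\deg p_1,\deg p_2)$ is the \emph{bidegree} of $\Gamma$. We let $\Gamma$ act on divisors by $p_{2*}p_1^*$, and on $S$ by $t_\Gamma=p_{1*}p_2^*$.
\end{defn}

Since $N$ is prime, every endomorphism of $J_\CC$ lies in the Hecke algebra (Ribet and Mazur; see \cite[Proposition II.9.5]{Mazur}). In particular $\operatorname{End}(J_\CC)$ is commutative, and each $f\in\cB$ is an eigenvector of $t_\Gamma$ with a real eigenvalue $t_\Gamma(f)$. We put
\[
u_\Gamma(f)=t_\Gamma(f)/\sqrt{ab}.
\]

\begin{lemma}\label{lemma_HS}
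We have $\displaystyle\sum_{f\in\cB}u_\Gamma(f)^2\le1+\frac{g-1}{\max(a,b)}$.
\end{lemma}

\begin{proof}
The transpose of $\Gamma$ acts on $S$ by the adjoint of $t_\Gamma$, which is $t_\Gamma$. The Lefschetz formula therefore gives
\[
\Gamma\cdot\Gamma=2ab-2\sum_f t_\Gamma(f)^2 .
\]
By the adjunction and Riemann--Hurwitz formulas,
\[
\Gamma\cdot\Gamma+(a+b)(2g-2)\ \ge\ 2g(\widetilde\Gamma)-2\ \ge\ \max(a,b)(2g-2).
\]
Hence $\sum_f t_\Gamma(f)^2\le ab+\min(a,b)(g-1)$. Now divide by $ab$.
\end{proof}

\subsection{Correspondences of small degree}
For $n$ prime to $N$, let $\Gamma_n$ be the correspondence that sends a pair $(E,H)$ to its quotients by the cyclic subgroups of $E$ of order $n$. Its normalization is $X_0(Nn)$, and both of its degrees equal $\psi(n)=n\prod_{p\mid n}(1+1/p)$. We put $\Gamma_n^w=(1\times w)(\Gamma_n)$. The Hecke correspondence $T_n$ equals $\sum_{k^2\mid n}\Gamma_{n/k^2}$. By M\"obius inversion,
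\begin{equation}\label{eq_mobius}
t_{\Gamma_n}(f)=\sum_{k^2\mid n}\mu(k)\,a_f(n/k^2),
\end{equation}
where $a_f(n)$ denotes the $n$th Fourier coefficient of $f$.

\begin{proposition}\label{prop_small}
Suppose that $N$ exceeds a suitable absolute constant. If $\Gamma$ has bidegree $(a,b)$ with $\max(a,b)\le N^{3/4}$, then $\Gamma=\Gamma_n$ or $\Gamma=\Gamma_n^w$ for some $n$ prime to $N$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\Gamma$ commutes with $T=\Gamma_2$ on divisors.} The two commute on $J$. So for all points $x,y$ we have a linear equivalence
\[
\Gamma T(x)+T\Gamma(y)\ \sim\ T\Gamma(x)+\Gamma T(y)
\]
between effective divisors of degree $6a$. By \cite{Abramovich}, the gonality of $X$ is at least $\frac{7}{800}(N+1)$, which exceeds $6N^{3/4}$ for large $N$. The two divisors are therefore equal. Given $x$, for all but finitely many $y$ the terms involving $y$ have support disjoint from the terms involving $x$. Hence $\Gamma T(x)=T\Gamma(x)$.

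\emph{Step 2: $\Gamma$ preserves the hyperbolic measure.} This step and the next follow the idea of \cite{ClozelUllmo}. Each $\Gamma_{2^j}$ is a polynomial in $T$, so it commutes with $\Gamma$. Let $\nu$ be the hyperbolic probability measure on $X(\CC)$. For every non-cuspidal point $x$, the measures $\Gamma_{2^j}(x)/\psi(2^j)$ converge weakly to $\nu$ as $j\to\infty$, by the equidistribution of Hecke points \cite{COU}. Choose $x$ so that neither $x$ nor any point of $\Gamma(x)$ is a cusp. Dividing $\Gamma\,\Gamma_{2^j}(x)=\Gamma_{2^j}\Gamma(x)$ by $\psi(2^j)$ and passing to the limit, we obtain
\begin{equation}\label{eq_measure}
p_{2*}p_1^*\nu=a\nu.
\end{equation}

\emph{Step 3: the branches of $\Gamma$ are isometries.} On a small disc around a general point of $X$, the multivalued map $p_1\circ p_2^{-1}$ has $b$ branches, all unramified and avoiding the cusps and elliptic points. Let $\rho\,|dz|^2$ be the hyperbolic metric on the disc, and let $\rho_1|dz|^2,\dots,\rho_b|dz|^2$ be the pull-backs of the hyperbolic metric by the branches. Then
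\[
\Delta\log\rho=2\rho,\qquad\Delta\log\rho_k=2\rho_k,\qquad \sum_k\rho_k=a\rho,
\]
the last by \eqref{eq_measure}. Give the index $k$ the weight $\rho_k/a\rho$. A direct computation shows that $\Delta\log\sum_k\rho_k$ is the weighted mean of the $\Delta\log\rho_k$ plus the weighted variance of the vectors $\nabla\log\rho_k$. With the Cauchy--Schwarz inequality, this gives
\[
2\rho=\Delta\log\sum_k\rho_k\ \ge\ \frac{2}{a\rho}\sum_k\rho_k^2\ \ge\ \frac{2a}{b}\,\rho .
\]
Thus $a\le b$. The same argument for the transpose of $\Gamma$ gives $b\le a$. So equality holds throughout, and $\rho_k=\rho$ for every $k$.

\emph{Step 4: identification of $\Gamma$.} By Step 3, a branch of $\Gamma$ lifts to an element $\gamma\in\operatorname{PSL}_2(\RR)$. By analytic continuation, $(z,\gamma z)$ maps into $\Gamma$ for every $z$ in the upper half plane. Taking $z$ very general, we see that $\Gamma_0(N)\gamma\Gamma_0(N)$ consists of at most $a$ cosets $\Gamma_0(N)\gamma\delta$. Hence $\gamma$ commensurates $\Gamma_0(N)$, so it lies in $\operatorname{PGL}_2(\QQ)^+$, and
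\[
[\Gamma_0(N):\Gamma_0(N)\cap\gamma^{-1}\Gamma_0(N)\gamma]\le a<N .
\]
The closure of $\Gamma_0(N)$ in $\operatorname{SL}_2(\QQ_N)$ is the stabilizer of an edge $e$ of the Bruhat--Tits tree, and the orbit of any other edge under this group has at least $N$ elements. The inequality therefore forces $\gamma^{-1}e=e$ as an unoriented edge. The Fricke matrix $w$ reverses $e$, so one of $\gamma$ and $w\gamma$ fixes both ends of $e$. That element is represented by a primitive integral matrix which is upper triangular modulo $N$ and has determinant $n$ prime to $N$. The graph of such a matrix maps into $\Gamma_n$. Hence $\Gamma$ has infinitely many points in common with $\Gamma_n$ or with $\Gamma_n^w$, and is equal to it.
\end{proof}

\subsection{Averages against central values}
For $f\in\cB$ and a correspondence $\Gam{}$\unskip, written $\Gamma$, put
\[
\omega_f=\frac{L(f,1)}{4\pi\langle f,f\rangle},\qquad \langle f,f\rangle=\int_{\Gamma_0(N)\backslash\mathbb H}|f|^2\,dx\,dy,\qquad m(\Gamma)=\sum_{f\in\cB}\omega_f\,u_\Gamma(f).
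\]
The number $\omega_f$ is real, and it vanishes unless $f\in S_e$. In Appendix~\ref{app_moments} we check that, for all $\epsilon>0$ and $n\geq1$,
\begin{equation}\label{eq_moments}
\sum_f\omega_f^2\ll_\epsilon N^{-1/2+\epsilon},\qquad\qquad \sum_f\omega_f\,a_f(n)=1+O_\epsilon\big(n^{3/2}N^{-1/2+\epsilon}\big).
\end{equation}

\begin{proposition}\label{prop_average}
For $N$ as in Proposition~\ref{prop_small}, the following hold with absolute implied constants.
\begin{itemize}
\item[i)] For every $n$ prime to $N$, we have $m(\Gamma_n)=\mu(n)^2/\psi(n)+O(N^{-1/9})$.
\item[ii)] If $\Gamma$ is not of the form $\Gamma_n$ or $\Gamma_n^w$, then $m(\Gamma)=O(N^{-1/9})$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $\max(a,b)>N^{3/4}$. Since $g\le N$, the Cauchy--Schwarz inequality, Lemma~\ref{lemma_HS} and \eqref{eq_moments} give
\[
m(\Gamma)^2\ll_\epsilon N^{-1/2+\epsilon}\,(1+N^{1/4}),
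\]
so that $m(\Gamma)=O(N^{-1/9})$. By Proposition~\ref{prop_small}, this proves (ii). It also proves (i) when $\psi(n)>N^{3/4}$, because the main term is then at most $N^{-3/4}$.

Now suppose that $n\le\psi(n)\le N^{3/4}$. We have $\sum_{k^2\mid n}\mu(k)=\mu(n)^2$, so \eqref{eq_mobius} and \eqref{eq_moments} give
\[
m(\Gamma_n)=\frac{\mu(n)^2}{\psi(n)}+O_\epsilon\big(n^{1/2}N^{-1/2+\epsilon}\big).
\]
The error term is $O_\epsilon(N^{-1/8+\epsilon})$.
\end{proof}

\section{Selmer families on modular curves are global}\label{sec_global}

\subsection{Fibres of the sum map}\label{subsec_fibres}
We first show that the main term in Proposition~\ref{prop_average}(i) is a positive definite kernel. For a prime $p\neq N$, let $\cT_p$ be the set of vertices of a $(p+1)$-regular tree with a base vertex. Let $\cT$ be the set of elements of $\prod_{p\ne N}\cT_p$ that equal the base vertex at almost all $p$. For $x,y\in\cT$, put $n(x,y)=\prod_p p^{\operatorname{dist}(x_p,y_p)}$.

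\begin{lemma}\label{lemma_tree}
Let $x_1,\dots,x_r\in\cT$ be distinct and put $n_{ij}=n(x_i,x_j)$. Every eigenvalue of the symmetric matrix $\big(\mu(n_{ij})^2/\psi(n_{ij})\big)$ is at least $18^{1-r}$.
\end{lemma}

\begin{proof}
Let $A_p$ be the adjacency operator on $\ell^2(\cT_p)$ and put $k_p=1+A_p/(p+1)$. The $(i,j)$ entry of our matrix is $\prod_pk_p(x_{i,p},x_{j,p})$. As $\|A_p\|=2\sqrt p$, we have
\[
k_p\ \ge\ 1-\frac{2\sqrt p}{p+1}\ \ge\ 1-\frac{2\sqrt2}{3}\ >\ \frac1{18}.
\]
Choose a set $P$ of at most $r-1$ primes such that the $x_i$ have distinct images in $\prod_{p\in P}\cT_p$. Our matrix is the entrywise product $B\circ B'$, where $B$ collects the factors with $p\in P$ and $B'$ the others. The matrix $B$ is a principal submatrix of $\bigotimes_{p\in P}k_p$, so $B-18^{1-r}I$ is positive semidefinite. By the Schur product theorem, $B'$ is positive semidefinite, and its diagonal entries are $1$. By the same theorem,
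\[
B\circ B'-18^{1-r}I=(B-18^{1-r}I)\circ B'
\]
is positive semidefinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_indep_intro}]
Let $\Gamma_{ij}$ be the image of $(\varphi_i,\varphi_j):C\to X\times X$, and put $d_i=\deg\varphi_i$. If $C\to\widetilde\Gamma_{ij}$ has degree $e$, then $\Gamma_{ij}$ has bidegree $(d_i/e,d_j/e)$ and $\varphi_{i*}\varphi_j^*=e\,t_{\Gamma_{ij}}$. In terms of the $L^2$ inner products on holomorphic differentials, this gives
\[
(\varphi_i^*f,\varphi_j^*f)_C=\sqrt{d_id_j}\;u_{\Gamma_{ij}}(f)\,(f,f)_X\qquad(f\in\cB).
\]
Suppose that $\sum_i\lambda_i\varphi_i^*$ vanishes on $S_e$, with $\lambda_i\in\RR$, and put $\beta_i=\lambda_i\sqrt{d_i}$. Since $\omega_f=0$ for $f\notin S_e$, we obtain
\begin{equation}\label{eq_gram}
0=\sum_{f\in\cB}\omega_f\,\frac{\|\sum_i\lambda_i\varphi_i^*f\|_C^2}{\|f\|_X^2}=\sum_{i,j}\beta_i\beta_j\,m(\Gamma_{ij}).
\end{equation}

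To evaluate the right-hand side, choose $P\in C(\CC)$ outside a countable set and put $x_i=\varphi_i(P)$. We may arrange that no $x_i$ is a cusp or a CM point. We may also arrange that $(x_i,x_j)$ lies on one of the curves $\Gamma_n$, $\Gamma_n^w$ only if $\Gamma_{ij}$ is equal to that curve.

Let $x=(E,H)$ be a non-CM point, and let $O(x)$ be its orbit under isogenies of degree prime to $N$. Since $\operatorname{End}(E)=\ZZ$, this orbit is in bijection with the set of cyclic subgroups of $E$ of order prime to $N$, and hence with $\cT$. Under this bijection a pair $(y,y')$ lies on $\Gamma_n$ exactly when $n=n(y,y')$. We have $O(wx)=wO(x)$. This orbit is different from $O(x)$, because $E$ has no endomorphism whose degree is divisible by $N$ exactly once.

Replacing $\varphi_i$ by $w\varphi_i$ preserves our hypotheses and only changes the sign of $\varphi_i^*$ on $S_e$. We may therefore assume that $O(x_j)\ne wO(x_i)$ for all $i,j$. Then no $\Gamma_{ij}$ is of the form $\Gamma_n^w$, and $\Gamma_{ij}$ is of the form $\Gamma_n$ exactly when $O(x_i)=O(x_j)$. The points $x_i$ are distinct, since $\Gamma_{ij}$ is not the diagonal $\Gamma_1$ for $i\ne j$.

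Group the indices according to the orbits $O(x_i)$. By Proposition~\ref{prop_average}, the entries of the matrix $(m(\Gamma_{ij}))$ are within $O(N^{-1/9})$ of those of a block diagonal matrix whose blocks are as in Lemma~\ref{lemma_tree}. Hence \eqref{eq_gram} gives
\[
0\ \ge\ \big(18^{1-d}-c_0\,d\,N^{-1/9}\big)\sum_i\beta_i^2
\]
for an absolute constant $c_0$. If the absolute constant $c$ is large enough, the factor in brackets is positive for all $d\geq1$ and $N\ge c^d$. Then all $\lambda_i$ vanish.
\end{proof}

We fix such a constant $c$, and enlarge it so that $c^d>12d^2+1$ for all $d\ge1$.

\begin{corollary}\label{cor_fibres}
Let $N\ge c^d$ be prime and let $t\in J_e(\overline\QQ)$. There is a finite set $F\subset X(\overline\QQ)$ such that
\[
Z_t=\Big\{(x_1,\dots,x_d)\in X^d_{\overline\QQ}:\ \sum_i\pi\iota(x_i)=t\Big\}
\]
is contained in the union of the closed subsets $\{x_i\in F\}$, for $1\le i\le d$, and $\{x_j=wx_i\}$, for $i\ne j$.
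\end{corollary}

\begin{proof}
There are finitely many irreducible components. It suffices to show that each of them either has a constant coordinate or lies in one of the sets $\{x_j=wx_i\}$. Suppose that a component $Z$ does neither. Choose a point of $Z(\CC)$ outside all the sets $\{x_j=wx_i\}$, and a second point which differs from the first in every coordinate. Join them by an irreducible one-dimensional closed subvariety of $Z_\CC$, and let $C$ be its normalization.

The coordinates are non-constant maps $\varphi_i:C\to X_\CC$ with $\varphi_j\ne w\varphi_i$. The map $\sum_i\pi\iota\varphi_i$ is constant, so $\sum_i\varphi_i^*$ vanishes on $S_e$. After collecting equal maps, this is a linear relation with positive coefficients, which contradicts Theorem~\ref{thm_indep_intro}.
\end{proof}

\subsection{Proof of the main theorem}\label{subsec_proof}
For $X_1(N)$, the following lemma will replace the hypothesis \textbf{(Inv)}.

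\begin{lemma}\label{lemma_local}
Let $L/\QQ_N$ be a finite extension and let $x\in X(L)$. If both $x$ and $wx$ lift to $X_1(N)(L)$, then $N-1\le12[L:\QQ_N]$.
\end{lemma}

\begin{proof}
Let $\chi$ be the mod $N$ cyclotomic character of $G_L$. Its image is cyclic of order at least $(N-1)/[L:\QQ_N]$, so it suffices to show that $\chi^{12}=1$.

The involution $w$ exchanges the two cusps of $X$, and the cusps of $X_1(N)$ above one of them have residue field $\QQ(\mu_N)^+$. So $\chi^2=1$ if $x$ is a cusp.

Otherwise, the two lifts are pairs $(E,P)$ and $(E',P')$ over $L$. There is an isomorphism $\alpha:E/\langle P\rangle\to E'$ over $\overline L$ which carries $E[N]/\langle P\rangle$ to $\langle P'\rangle$. The group $G_L$ acts on the first subgroup by $\chi$ and on the second trivially. Thus, for $\sigma\in G_L$, the automorphism $\alpha^{-1}\circ\sigma(\alpha)$ of $E/\langle P\rangle$ acts on $E[N]/\langle P\rangle$ by $\chi(\sigma)^{-1}$. The order of this automorphism divides $12$.
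\end{proof}

\begin{theorem}\label{thm_global}
Let $N\ge c^d$ be prime and let $(x_v)$ be a Selmer family on $X_K$. Suppose that $K$ satisfies \textup{\textbf{(Inv)}}, or that $x_v$ lifts to $X_1(N)(K_v)$ for every $v\mid N$. Then $(x_v)$ is global.
\end{theorem}

\begin{proof}
Choose a finite Galois extension $M/\QQ$ containing $K$, and a class $\xi\in\Sel(M,J)$ with $\xi_u=\iota(x_v)$ for $u\mid v$. The group $G=\Gal(M/\QQ)$ acts on $\Sel(M,J)$. For $\sigma\in G$, the localization $(\sigma\xi)_u$ is the image of $\xi_{\sigma^{-1}u}$ under the isomorphism $\sigma:M_{\sigma^{-1}u}\to M_u$. Hence
\[
(\sigma\xi)_u=\iota(x_{\sigma,u})
\]
for a point $x_{\sigma,u}$ of $X$ which is defined over the closure of $\sigma(K)$ in $M_u$. A Selmer class is determined by its localizations, so $\xi$ is fixed by $\Gal(M/K)$.

Let $\sigma_1,\dots,\sigma_d$ represent $G/\Gal(M/K)$, and put $t=\sum_i\pi(\sigma_i\xi)\in\Sel(M,J_e)$. We have
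\[
[M:K]\,t=\operatorname{res}_{M/\QQ}\operatorname{cor}_{M/\QQ}\pi(\xi).
\]
By \eqref{eq_KL}, the class $t$ is torsion, so it is a point of $J_e(M)_{\rm tors}$. Localizing, we find that
\[
(x_{\sigma_1,u},\dots,x_{\sigma_d,u})\in Z_t\qquad\text{for every finite place $u$ of $M$.}
\]
Let $F$ be as in Corollary~\ref{cor_fibres}. We enlarge $M$, which does not change the point $t$, so that $F\subset X(M)$.

Define $W:\Sel(M,J)\to\Sel(M,J)$ by $W(\eta)=w_*\eta+\iota(w\infty)$. This is an involution which commutes with $G$, and its local counterparts send $\iota(x)$ to $\iota(wx)$. By Corollary~\ref{cor_fibres}, at each finite place of $M$ at least one of the finitely many classes
\[
\sigma_i\xi-\iota(a)\quad(1\le i\le d,\ a\in F),\qquad\qquad\sigma_j\xi-W(\sigma_i\xi)\quad(i\ne j)
\]
has trivial localization. By Lemma~\ref{lemma_cheb}, one of them is zero.

If $\sigma_i\xi=\iota(a)$, then $\xi=\iota(\sigma_i^{-1}a)$. The point $\sigma_i^{-1}a$ is fixed by $\Gal(M/K)$ and equals $x_v$ for all $v$, so the family is global. We may therefore assume that
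\begin{equation}\label{eq_fricke}
\tau\xi=W(\xi)\qquad\text{for some }\tau\in G.
\end{equation}

Suppose that $K$ satisfies \textbf{(Inv)}. Let $H\subset G$ be the stabilizer of $\xi$, so that $M^H\subset K$. The stabilizer of $W(\xi)$ is also $H$, so \eqref{eq_fricke} shows that $\tau$ normalizes $H$. Moreover $\tau^2\xi=W(W(\xi))=\xi$. Thus $\tau$ induces an automorphism of $M^H$ whose square is trivial. By \textbf{(Inv)}, this automorphism is trivial, so $\tau\in H$ and $W(\xi)=\xi$. Every $x_v$ is then a fixed point of $w$. There are finitely many such points, and Corollary~\ref{cor_finite} shows that the family is global.

Suppose instead that $x_v$ lifts to $X_1(N)(K_v)$ for all $v\mid N$. Choose a place $u\mid N$ of $M$, and let $L$ be the closure of the compositum $K\cdot\tau(K)$ in $M_u$. Then $[L:\QQ_N]\le d^2$. Both $x_{1,u}$ and $x_{\tau,u}$ lift to $X_1(N)(L)$, and $x_{\tau,u}=wx_{1,u}$ by \eqref{eq_fricke}. Lemma~\ref{lemma_local} gives $N\le12d^2+1$, contrary to the choice of $c$. So \eqref{eq_fricke} does not occur in this case.
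\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main_intro}]
In both cases there is a non-constant $K$-morphism $Y\to X$, which in case (i) factors through $X_1(N)$. In particular $Y$ has genus at least two. Let $(y_v)$ be a Selmer family on $Y$. Its image on $X$ satisfies the hypotheses of Theorem~\ref{thm_global}, so it comes from a point of $X(K)$. The $y_v$ then lie in the finite fibre above this point, and $(y_v)$ is global by Corollary~\ref{cor_finite}. The assertion about Selmer sections follows from Proposition~\ref{prop_sections}.
\end{proof}

\subsection{Relation to the section conjecture and the Brauer--Manin obstruction}
We quote the main theorem of the preprint \cite{OpenAI}.

\begin{theorem}[\cite{OpenAI}]\label{thm_padic}
Let $Y$ be a smooth, proper, geometrically connected curve of genus at least two over a finite extension $L$ of $\QQ_p$. Then every section of $\pi_1(Y)\to G_L$ comes from a point of $Y(L)$.
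\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor_intro}]
i) By Theorem~\ref{thm_padic}, every section of $Y$ is a Selmer section. So the map is surjective by Theorem~\ref{thm_main_intro}. If $s_a=s_b$, then the Kummer class of $[a-b]$ vanishes, and $a=b$ by the Mordell--Weil theorem.

ii) The curve $Y$ has a rational cusp $o$. An adelic point of a curve that is orthogonal to the Brauer group survives all finite abelian descents. Its image under $y\mapsto[y-o]$ is therefore the localization of a class in the profinite Selmer group of the Jacobian \cite[\S\S6--7]{Stoll}. Its finite components thus form a Selmer family, and Theorem~\ref{thm_main_intro} applies.
\end{proof}

\appendix
\section{Two estimates for central values}\label{app_moments}
We verify \eqref{eq_moments}. The argument is standard; compare \cite{Duke}. We use the bound $|a_f(n)|\le\sigma_0(n)\sqrt n$, where $\sigma_0$ is the divisor function, and the lower bound $\langle f,f\rangle\gg_\epsilon N^{1-\epsilon}$ of Hoffstein--Lockhart \cite{HL}.

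Let $\varepsilon_f=\pm1$ be the root number of $f$. Splitting the integral $L(f,1)=2\pi\int_0^\infty f(iy)\,dy$ at $y=1/R$ gives, for every $R>0$,
\begin{equation}\label{eq_afe}
L(f,1)=\sum_{k\ge1}\frac{a_f(k)}{k}\Big(e^{-2\pi k/R}+\varepsilon_f\,e^{-2\pi kR/N}\Big).
\end{equation}
With $R=\sqrt N$ we get $L(f,1)\ll_\epsilon N^{1/4+\epsilon}$, and so $\omega_f\ll_\epsilon N^{-3/4+\epsilon}$. Since $\#\cB\le N$, this proves the first estimate.

For the second we use Petersson's formula \cite[Chapter 14]{IK}:
\[
\sum_{f\in\cB}\frac{a_f(k)a_f(n)}{4\pi\langle f,f\rangle\sqrt{kn}}=\delta_{kn}-2\pi\sum_{q\geq1,\ N\mid q}\frac{\operatorname{Kl}(k,n;q)}{q}\,J_1\Big(\frac{4\pi\sqrt{kn}}{q}\Big).
\]
Here $\operatorname{Kl}$ is the Kloosterman sum and $J_1$ is the Bessel function. Weil's bound gives $|\operatorname{Kl}(k,n;q)|\le\sigma_0(q)\sqrt{nq}$, and $|J_1(x)|\le x/2$ for $x\geq0$. Hence
\begin{equation}\label{eq_pet}
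\sum_{f\in\cB}\frac{a_f(k)a_f(n)}{4\pi\langle f,f\rangle}=n\,\delta_{kn}+O\big(k\,n^{3/2}N^{-3/2}\big).
\end{equation}
Take $R=N(\log N)^2$ in \eqref{eq_afe}. The terms involving $\varepsilon_f$ add up to $O(N^{-10})$, and so contribute $O(nN^{-9})$ to $\sum_f\omega_fa_f(n)$. Applying \eqref{eq_pet} to the other terms, we obtain
\[
\sum_{f\in\cB}\omega_f\,a_f(n)=e^{-2\pi n/R}+O\big(R\,n^{3/2}N^{-3/2}\big)=1+O\big(n^{3/2}N^{-1/2}(\log N)^2\big),
\]
as required.

\end{document}
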